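# The rational homology of the space of unlinks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the rational homology of the space of $n$-component unlinks in $\mathbb R^3$, for every $n$ and in every degree. This answers, with rational coefficients, Kupers' question about the stable homology of these spaces: it is the homology of the triple loop space of an explicit infinite wedge of spheres. We also obtain a sharp rational stable range, and the integral homology of the space of parametrised unlinks.

## 1. Introduction

Let $\mathcal L_n$ be the space of smooth $n$-component unlinks in $\mathbb R^3$, unparametrised, unoriented and unordered.

### Previous results

- The group $\pi_1\mathcal L_n$ is the string motion group. Jensen, McCammond and Meier [JMM] gave a basis of rooted forests for the cohomology of its pure subgroup. Wilson [W] decomposed this basis under the hyperoctahedral group $W_n$ and used transfer to prove that $\pi_1\mathcal L_n$ is rationally acyclic. Griffin [Gr] gave a method for its integral homology. These results do not compute $H_*(\mathcal L_n)$, because $\mathcal L_n$ is not aspherical.
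- Brendle and Hatcher [BH] proved that $\mathcal L_n$ is equivalent to a configuration space of round circles.
- Kupers [K] proved that $H_k(\mathcal L_n;\mathbb Z)\to H_k(\mathcal L_{n+1};\mathbb Z)$ is injective, and bijective for $k\le (n-2)/2$. He asked what the stable homology is. He showed that it is the homology of some triple loop space, computed $H_1$, and ruled out the two obvious candidates.
- Boyd and Bregman [BB] gave a semi-simplicial model for spaces of split links, computed their fundamental groups, and listed their homology as a future direction. Related models for reducible 3-manifolds appear in [BBS].

To my knowledge, neither the stable nor the general unstable Betti numbers of $\mathcal L_n$ were known.

### New results

Put $A=\bigoplus_{n\ge0}H_*(\mathcal L_n;\mathbb Q)$ and call $n$ the *weight*. Placing links in disjoint balls makes $A$ a Poisson algebra with bracket of degree 2. The point class $x\in H_0(\mathcal L_1)$ acts by stabilisation.

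Our Lie algebras have brackets of degree 2. Write $\operatorname{Lie}(Y)$ for the free one on a graded vector space $Y$, and $\operatorname{Pois}(Y)=\operatorname{Sym}(\operatorname{Lie}Y)$ for the free Poisson algebra. Let $\sigma$ raise degree by 1. The Chevalley–Eilenberg complex of a Lie algebra $\mathfrak a$ is
$$C_j(\mathfrak a)=\operatorname{Sym}^j(\sigma\mathfrak a),\qquad \partial:C_j\to C_{j-1}.$$
With these conventions $\partial$ raises degree by 1. Let $f,g$ be symbols of weight 1 and degrees $0,2$.

**Theorem A.** *There is an isomorphism of Poisson algebras*
$$A\cong\mathbb Q[x]\otimes\operatorname{Pois}(V),\qquad [x,-]=0.$$
*The bigraded vector space $V$ is determined, by induction on weight, by*
$$V\cong\mathbb Qy\ \oplus\bigoplus_{j=2,4,6,\dots}\Big(f\otimes (C_j/\partial C_{j+1})\ \oplus\ g\otimes\partial C_j\Big),\tag{1}$$
*where $y$ has weight 2 and degree 3, and $C_j=C_j(\mathbb Qx\times\operatorname{Lie}V)$.*

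To make this numerical, let $q$ record weight and $t$ degree, and set
$$\operatorname{Exp}_z\Big(\sum b_{n,k}q^nt^k\Big)=\prod_{k\text{ odd}}(1+zq^nt^k)^{b_{n,k}}\prod_{k\text{ even}}(1-zq^nt^k)^{-b_{n,k}}.$$

**Corollary B.** *Let $a_m=\sum_{2\le j\le m,\ j\text{ even}}(-t)^{m-j}$. The equations*
$$\operatorname{Exp}_1(t^2\ell)=\frac1{1-t^2v},\qquad \sum_m s_mz^m=\operatorname{Exp}_z(tq+t\ell),$$
$$(1+q^2t^5)\,v=q^2t^3+q(1+t^3)\sum_{m\ge2}a_ms_m$$
*recursively determine series $v,\ell$ divisible by $q^2$, and*
$$\sum_{n,k}\dim H_k(\mathcal L_n;\mathbb Q)\,q^nt^k=\frac{\operatorname{Exp}_1(\ell)}{1-q}.$$

The recursion gives $v=q^2t^3+q^4t^5+q^5(t^8+t^{11})+q^6t^7+\cdots$ and the following table.

| $n$ | Poincaré series of $\mathcal L_n$ |
|---|---|
| 2, 3 | $1+t^3$ |
| 4 | $1+t^3+t^5+t^8$ |
| 5 | $1+t^3+t^5+2t^8+t^{11}$ |
| 6 | $1+t^3+t^5+t^7+3t^8+t^{10}+2t^{11}$ |
| $\infty$ | $1+t^3+t^5+t^7+3t^8+t^9+4t^{10}+4t^{11}+8t^{12}+\cdots$ |

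**Corollary C.** *The map $H_k(\mathcal L_n;\mathbb Q)\to H_k(\mathcal L_{n+1};\mathbb Q)$ is bijective for $k\le n+1$. For every odd $n$ it fails to be surjective when $k=n+2$. The identity component of the group completion of $\bigsqcup_n\mathcal L_n$ is rationally equivalent, as a triple loop space, to*
$$\Omega^3\bigvee_b S^{|b|+3},$$
*where $b$ runs through a homogeneous basis of $V$.*

**Theorem D.** *Let $\mathrm{Emb}_n$ be the space of smooth embeddings $\bigsqcup_nS^1\to\mathbb R^3$ whose image is an unlink. Then*
$$H_*(\mathrm{Emb}_n;\mathbb Z)\cong H_*(SO(3)^n;\mathbb Z)\otimes J_n,$$
*where $J_n$ is free abelian with Poincaré polynomial $\prod_{j=1}^{n-1}(1+nt+jt^2)$.*

We do not determine the torsion in the homology of $\mathcal L_n$ itself.

### Method

The key idea is Wilson's: decompose the homology of the ordered, oriented object by rooted forests, follow the signed permutations through this decomposition, and transfer. For the space of unlinks, the vertices of the forests carry homology classes of configuration spaces. There is also a nonzero differential, coming from the Euler class of $S^2$. We identify it in §5 and compute its homology in §6.

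Nesting forests were used for circles in the plane in [CGZ]. I also recall unpublished work of Griffin on configuration spaces of circles, and claim no priority for the auxiliary Proposition 2.

## 2. Conventions and quoted results

Coefficients are rational unless stated otherwise. Tensor products obey the Koszul sign rule.

A *ring* is a Euclidean circle in the open unit ball $B\subset\mathbb R^3$. For a finite set $I$, let $X(I)$ be the space of $I$-labelled, oriented, disjoint, pairwise unlinked rings. Unit normals define
$$\nu:X(I)\to(S^2)^I.$$
Let $e$ be the vertical unit vector. The fibre over $(e,\dots,e)$ is the space $U(I)$ of disjoint horizontal rings. The group $W_n=\{\pm1\}\wr S_n$ acts freely on $X(n)$.

We use the following known results.

**(F1)** The inclusion $X(n)/W_n\to\mathcal L_n$ is a homotopy equivalence, and $\nu$ is a quasifibration [BH, Theorem 1 and the proof of Proposition 2.2]. The latter is proved there over $(\mathbb RP^2)^n$, and we pass to the cover. Rescaling shows that using $B$ in place of $\mathbb R^3$ changes neither total space nor fibres up to homotopy.

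**(F2)** The homology operads of little 3-balls and little 2-discs are the Poisson operad, with bracket of degree 2, and the Gerstenhaber operad. The group $H_*(\operatorname{Conf}_k\mathbb R^r;\mathbb Z)$ is free, with Poincaré polynomial $\prod_{i<k}(1+it^{r-1})$ [C].

**(F3)** Rotation of the plane induces the Batalin–Vilkovisky operator on the Gerstenhaber operad. On a free Gerstenhaber algebra, this is the Chevalley–Eilenberg differential of the underlying free Lie algebra [Ge].

**(F4)** The complex $C(\operatorname{Lie}Y)$ has homology $\mathbb Q$ for $j=0$, $\sigma Y$ for $j=1$, and zero otherwise. By the Künneth formula, $C(\mathbb Qx\times\operatorname{Lie}Y)$ has homology
$$\mathbb Q,\qquad\mathbb Q\sigma x\oplus\sigma Y,\qquad\sigma x\cdot\sigma Y$$
for $j=0,1,2$, and zero for $j\ge3$.

We also use naturality and cross products for the homology Serre spectral sequence. These apply to quasifibrations by passing to path fibrations.

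## 3. Operations on unlinks

Let $\mathcal B(k)$ be the space of $k$ labelled disjoint closed round balls in $B$, and put $P(k)=H_*(\mathcal B(k))$.

For $w\in S^2$, let $R_w$ be the oriented ring with centre $0$, radius $1/2$ and normal $w$. Let $N(k)$ be the space of pairs consisting of $w\in S^2$ and a point of $\mathcal B(k)$ whose balls miss $R_w$. If $F(k)$ is the fibre over $e$, then
$$N(k)=SO(3)\times_{SO(2)}F(k).$$
Inserting configurations into the balls, using only translations and dilations, gives maps
$$\mathcal B(k)\times\prod_iX(I_i)\to X\Big(\bigsqcup I_i\Big),\qquad N(k)\times\prod_iX(I_i)\to X\Big(\{*\}\sqcup\bigsqcup I_i\Big).\tag{2}$$
In the second map, $R_w$ is the ring labelled $*$. These maps preserve all normal vectors, and commute with relabelling and reversal of orientations.

Let $F^0(k)\subset F(k)$ be the locus where all $k$ centres lie in the open disc spanned by $R_e$. It is a closed submanifold of codimension $k$, and the heights of the centres trivialise its normal bundle. It is also the space of $k$ little discs in a disc. The Thom isomorphism therefore gives an $S_k$-equivariant identification
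$$G(k):=H_*(F(k),F(k)\smallsetminus F^0(k))\cong H_*(\operatorname{Conf}_k\mathbb R^2)\otimes(\sigma\mathbb Q)^{\otimes k}.$$
Put $M(k)=H_*(F(k))$, and let $\gamma:M(k)\to G(k)$ be the natural map.

By (F2), for a graded vector space $Y$,
$$G(Y):=\bigoplus_kG(k)\otimes_{S_k}Y^{\otimes k}\cong C(\operatorname{Lie}Y)\tag{3}$$
is the free Gerstenhaber algebra on $\sigma Y$. Its bracket is $\{\sigma a,\sigma b\}=\pm\sigma[a,b]$, with the usual suspension sign.

Let $\Delta$ denote the action of the fundamental class of $SO(2)$ on $M(k)$ and $G(k)$, so that $\Delta^2=0$. Let $\rho$ denote the half-turn about a horizontal coordinate axis. Both commute with $\gamma$.

**Lemma 1.**

(a) *The map $\gamma$ is surjective, also over $\mathbb Z$.*

(b) *Let $\mu,\lambda\in P(2)$ be the product and bracket, and let $\circ_i$ denote insertion in the $i$th ball. Then $\gamma(m\circ_i\mu)=0$. The class $\gamma(m\circ_i\lambda)$ is obtained from $\gamma(m)$ by inserting the Gerstenhaber bracket in the $i$th input.*

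(c) *Under (3), $\Delta=\pm\partial$, and $\rho$ acts on $C_j$ by $(-1)^j$.*

*Proof.* (a) Embed a solid torus $D^2\times S^1$ in $B\smallsetminus R_e$ so that it meets the spanning disc transversely, exactly in $D^2\times\{1\}$. Consider
$$\operatorname{Conf}_k(D^2)\times(S^1)^k\to F(k),\qquad((p_i),(\theta_i))\mapsto\text{small balls centred at }(p_i,\theta_i).$$
This map is transverse to $F^0(k)$. The preimage is $\operatorname{Conf}_k(D^2)\times\{1\}^k$, which maps to $F^0(k)$ by a homotopy equivalence. Cross products with $[(S^1)^k]$ therefore lift all classes of $G(k)$.

(b) Replace $\mathcal B(2)$ by the equivalent sphere of pairs of balls with radius $1/4$ and centres $\pm w/2$, for $w\in S^2$. Suppose the $i$th ball has height $h_i$ and radius $r_i$. After insertion, the two new heights are $h_i\pm r_iw_3/2$.

So $F(k)\times S^2\to F(k+1)$ is transverse to $F^0(k+1)$, with preimage $F^0(k)\times S^1$, where $S^1$ is the equator. On this preimage the map is insertion of little discs. Intersection with the equator kills the point class and takes $[S^2]$ to $[S^1]$. With the equator suitably oriented, this is the claim.

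(c) The group $SO(2)$ preserves heights, so the first statement is (F3). The half-turn negates all $k$ heights and reflects the plane, and the reflection negates each Gerstenhaber bracket. A product of $j$ Lie words in a total of $k$ letters has $k-j$ brackets. The sign is therefore $(-1)^k(-1)^{k-j}$. ∎

## 4. A forest basis

This section holds over both $\mathbb Z$ and $\mathbb Q$. Choose graded sections $s:G(k)\to M(k)$ of $\gamma$.

For a rooted forest $\varphi$ with vertex set $I$, write $\operatorname{rt}\varphi$ for the set of roots and $\operatorname{ch}i$ for the set of children of $i$. Iterating (2) gives
$$\Phi_\varphi:K_\varphi=\mathcal B(\operatorname{rt}\varphi)\times\prod_{i\in I}F(\operatorname{ch}i)\longrightarrow U(I).$$

**Proposition 2.** *The maps $\Phi_\varphi$ and the sections $s$ induce an isomorphism*
$$\bigoplus_\varphi P(\operatorname{rt}\varphi)\otimes\bigotimes_{i\in I}G(\operatorname{ch}i)\ \cong\ H_*(U(I)).$$

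*Proof.* In a horizontal configuration, write $i\prec j$ if ring $i$ lies in the open disc spanned by ring $j$. This is the descendant relation of a rooted forest. Let $U_\varphi$ be the set of configurations with forest $\varphi$. Write $\psi\le\varphi$ if the descendant relation of $\psi$ is contained in that of $\varphi$.

Since the rings are disjoint, each condition $i\prec j$ is closed in $U(I)$. Hence $U_{\le\varphi}=\bigcup_{\psi\le\varphi}U_\psi$ is open, and $U_\varphi$ is closed in it. Locally, $U_\varphi$ is cut out by requiring each child to have the same height as its parent. It is thus a submanifold, and these height differences trivialise its normal bundle.

A point of $U_\varphi$ consists of disjoint horizontal discs for the roots and, inside each disc, disjoint discs for its children. Take centres, measuring those of children relative to the parent disc. This gives
$$U_\varphi\simeq\operatorname{Conf}_{\operatorname{rt}\varphi}(\mathbb R^3)\times\prod_i\operatorname{Conf}_{\operatorname{ch}i}(\mathbb R^2).\tag{4}$$

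In the image of $\Phi_\varphi$, the disc of ring $i$ lies in a ball that meets only ring $i$ and its $\varphi$-descendants. So the image lies in $U_{\le\varphi}$. A child ring lies in its parent's disc exactly when the centre of its ball does. Hence
$$\Phi_\varphi^{-1}(U_\varphi)=K^0_\varphi:=\mathcal B(\operatorname{rt}\varphi)\times\prod_iF^0(\operatorname{ch}i).$$
Each child–parent height difference pulls back to a positive multiple of the corresponding height coordinate. Thus $\Phi_\varphi$ is transverse to $U_\varphi$. By (4), $K^0_\varphi\to U_\varphi$ is a homotopy equivalence.

List the forests $\varphi_1,\varphi_2,\dots$ in an order extending $\le$, and form the open sets $O_m=\bigcup_{l\le m}U_{\varphi_l}$. For $\varphi=\varphi_m$, the Thom isomorphism shows that
$$P(\operatorname{rt}\varphi)\otimes\bigotimes_iG(\operatorname{ch}i)=H_*(K_\varphi,K_\varphi\smallsetminus K_\varphi^0)\longrightarrow H_*(O_m,O_{m-1})$$
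is an isomorphism. The sections $s$ lift it to $H_*(O_m)$. The long exact sequences of the pairs $(O_m,O_{m-1})$ therefore split, and induction on $m$ finishes the proof. ∎

**Lemma 3.** *Let $m\in M(k)$ satisfy $\gamma(m)=0$, and let $a_i\in H_*(U(I_i))$ with each $I_i$ nonempty. Then $m(a_1,\dots,a_k)$ lies in the sum of the summands of Proposition 2 with at least two roots.*

*Proof.* Any forest above a tree is a tree. We may therefore list the forests with at least two roots first. The sum in question is then the image of $H_*(O)$, where $O$ is the set of configurations in which no ring encloses all the others.

Represent $m$ by a cycle in $F(k)\smallsetminus F^0(k)$. By compactness, there is $0<\epsilon<1$ such that each configuration in its support has a centre at distance at least $\epsilon$ from the closed spanning disc of $R_e$. Multiply all the radii by $\epsilon$. Each configuration now has a ball missing that disc, so every insertion lands in $O$. ∎

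**Proof of Theorem D.** By Proposition 2 and (F2), $J_n=H_*(U(n);\mathbb Z)$ is free. The exponential generating function $\tau(u)$ of the tree summands satisfies $\tau=u(1-t^2\tau)^{-1/t}$. That of all summands is $(1-t^2\tau)^{-1/t^2}$. By Lagrange inversion, the Poincaré polynomial of $J_n$ is
$$(n-1)!\,[\tau^{n-1}]\,(1-t^2\tau)^{-1/t^2-1-n/t}=\prod_{j=1}^{n-1}(1+nt+jt^2).$$

By (F1) and $\operatorname{Diff}(S^1)\simeq O(2)$, the space $\mathrm{Emb}_n$ is weakly equivalent to the pullback $\widetilde X$ of $X(n)$ along the bundle $SO(3)^n\to(S^2)^n$. The map $\widetilde X\to SO(3)^n$ has homotopy fibre $U(n)$ and trivial monodromy.

Rotating each factor $F(\operatorname{ch}i)$ before inserting extends $\Phi_\varphi$ to a map $SO(3)^n\times K_\varphi\to\widetilde X$ over $SO(3)^n$. Choose cycles in the $K_\varphi$ representing a basis of $J_n$. Cross products give a chain map
$$C^{\rm sing}_*(SO(3)^n)\otimes J_n\to C^{\rm sing}_*(\widetilde X).$$
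After passing to the path fibration and filtering by skeleta of the base, this map is an isomorphism on $E^2$. It is therefore a homology isomorphism. ∎

## 5. Transfer and the first differential

Take $W_n$-coinvariants of the rational Serre spectral sequence of $\nu:X(n)\to(S^2)^n$, and sum over $n$. By (F1) and transfer, the resulting spectral sequence $E^r$ converges to $A$. Write
$$(D,d)=(E^2,d^2),\qquad D_n=\big(H_*(S^2)^{\otimes n}\otimes H_*(U(n))\big)_{W_n}.$$
Each $D_n$ is finite-dimensional. All subspaces chosen below are homogeneous for weight, degree and Serre filtration degree.

By (2), $E^r$ is a spectral sequence of Poisson algebras. There are also operations
$$E^r(N(k))\otimes(E^r)^{\otimes k}\to E^r\tag{5}$$
that satisfy the Leibniz rule and raise weight by one. Here $E^r(N(k))$ is the spectral sequence of $N(k)\to S^2$.

From now on $f,g\in H_*(S^2)$ are the point class and the fundamental class. The bundle $SO(3)\to S^2$ has Euler number $\pm2$. So the Wang differential on $E^2(N(k))=H_*(S^2)\otimes M(k)$ is
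$$d(f\otimes m)=0,\qquad d(g\otimes m)=\pm2f\otimes\Delta m.\tag{6}$$
There are no later differentials for $N(k)$.

Reversing the ring acts on $E^2(N(k))$ by
$$f\otimes m\mapsto f\otimes\rho m,\qquad g\otimes m\mapsto-g\otimes\rho m.\tag{7}$$
Indeed, we may compose the reversal with the global rotation $\rho$, which acts trivially on $E^2$ because $SO(3)$ is connected. The composite covers a reflection of $S^2$ fixing $e$, and acts on $F(k)$ by $\rho$.

**Lemma 4.** *We have $[x,A]=0$. If $a\in D$ is a cycle, then $[x,a]$ is a boundary.*

*Proof.* In $F(1)\simeq B\smallsetminus R_e$, let $\alpha$ be the class of a meridian and $\beta$ the class of a sphere enclosing the ring. The operation $f\otimes\beta$ is $\pm[x,-]$.

The class $\Delta\alpha$ is represented by the torus around the ring, which is homologous to $\pm\beta$. By (6), $f\otimes\beta$ is a $d$-boundary. This proves the second assertion. It also shows that $\beta$ maps to zero in $H_2(N(1))$, which proves the first. ∎

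Let $D_+$ be the positive-weight part of $D$. Define a differential graded Lie algebra and its complex of indecomposables by
$$L=D_+/D_+^2,\qquad Q=L/[L,L].$$
Write $C_{\rm ev}$ and $C_{\rm odd}$ for the sums of the $C_j$ with $j$ even and odd.

**Proposition 5.** *Forgetting differentials, $D=\operatorname{Pois}(T)$ for a subspace $T\subset D_+$. In particular $L=\operatorname{Lie}(T)$. The operations (5) induce an isomorphism of complexes*
$$Q\cong f\otimes C_{\rm ev}(L)\ \oplus\ g\otimes C_{\rm odd}(L),\tag{8}$$
*where*
$$d(f\otimes c)=f\otimes dc,\qquad d(g\otimes c)=g\otimes dc\pm2f\otimes\partial c.$$

*Proof.* By averaging, choose the sections $s$ equivariantly for $S_k$ and $\rho$. Proposition 2 gives
$$H_*(S^2)^{\otimes I}\otimes H_*(U(I))\cong\bigoplus_\varphi P(\operatorname{rt}\varphi)\otimes\bigotimes_{i\in I}\big(H_*(S^2)\otimes G(\operatorname{ch}i)\big).$$
This isomorphism is induced on $E^2$ by the maps $\mathcal B(\operatorname{rt}\varphi)\times\prod_iN(\operatorname{ch}i)\to X(I)$. It is therefore equivariant: permutations relabel forests, and the sign change at $i$ acts on the $i$th factor by (7).

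Take coinvariants, and let $T$ be the sum of the tree summands. A forest is a set of trees, so
$$D=\bigoplus_kP(k)\otimes_{S_k}T^{\otimes k}=\operatorname{Pois}(T).$$
A tree is a root with a set of trees attached, so the operations give isomorphisms
$$\big(H_*(S^2)\otimes G(T)\big)_{\mathbb Z/2}\cong T\cong Q.\tag{9}$$

Now apply (5) to arbitrary elements of $D_+$ and project to $Q$. By Lemma 3, this gives a chain map
$$H_*(S^2)\otimes G(D_+)\to Q.\tag{10}$$
There is a natural surjection of Gerstenhaber algebras $G(D_+)=C(\operatorname{Lie}D_+)\to C(L)$. Its kernel is the Gerstenhaber ideal generated by two kinds of relations: $\sigma(ab)=0$, and the identification of the formal bracket of $a,b\in D_+$ with their bracket in $D$.

By associativity of insertion and Lemma 1(b), the map (10) respects both relations in every input. It is also invariant under reversal of the new ring. It therefore descends to a chain map
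$$\big(H_*(S^2)\otimes C(L)\big)_{\mathbb Z/2}\to Q.$$
Since $G(T)\to C(L)$ is an isomorphism, (9) shows that this map is bijective. Finally, (6), (7) and Lemma 1(c) identify its source with the complex in (8). ∎

Let $Z\subset D_+$ be the space of permanent cycles, meaning the elements on which all successive differentials vanish.

**Lemma 6.** *Let $Y\subset Z$ be a subspace, and let $c$ lie in the image of $C_{\rm ev}(\operatorname{Lie}Y)\to C_{\rm ev}(L)$. Then $f\otimes c$ and $g\otimes\partial c$ lie in the image of $Z\to Q$.*

*Proof.* By (3), Lemma 1(a) and linearity, we may assume $c=\gamma(m)(y_1,\dots,y_k)$ with $y_i\in Y$. By (6) and $\Delta^2=0$, both $f\otimes m$ and $g\otimes\Delta m$ are permanent cycles for $N(k)$. Applying them to $y_1,\dots,y_k$ gives elements of $Z$. Their images in $Q$ are $f\otimes c$ and $\pm g\otimes\partial c$. ∎

## 6. The homology of $L$

**Proposition 7.** *There is a subspace $V\subset Z$, concentrated in weights at least 2 and satisfying (1), such that*
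$$\mathbb Qx\times\operatorname{Lie}V\to H(L)$$
*is an isomorphism of Lie algebras.*

*Proof.* For any $V\subset Z$, the map is a Lie homomorphism by Lemma 4. We construct $V$ by induction on weight.

By (8), $D_1=\mathbb Qx$. Since $x$ has even degree, $[x,x]=0$. Thus $D_2$ has basis $x^2,y$, where $y$ corresponds to $g\otimes\sigma x$. These have degrees 0 and 3, so there are no differentials in weight 2. Put $V_2=\mathbb Qy$, in agreement with (1).

Let $n\ge3$. Suppose $V_{<n}$ has been chosen so that
$$\mathfrak a:=\mathbb Qx\times\operatorname{Lie}(V_{<n})\to H(L)$$
is bijective in weights less than $n$. We study the long exact sequence
$$\cdots\to H([L,L])_n\to H(L)_n\to H(Q)_n\xrightarrow{\ \delta\ }H([L,L])_n\to\cdots,\tag{11}$$
where the subscript is the weight and $\delta$ lowers degree by one.

*Step 1: a lower bound for the rank of $\delta$.* Since $L$ is free as a graded Lie algebra, (F4) gives an exact sequence of $d$-complexes
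$$\cdots\to C_3(L)\xrightarrow{\partial}C_2(L)\xrightarrow{\partial}\sigma[L,L]\to0.$$
For $j\ge2$, the space $C_j(L)_n$ involves only weights less than $n$. Its $d$-homology is therefore $C_j(\mathfrak a)_n$. By (F4), the truncated complex $C_{\ge2}(\mathfrak a)$ has homology only at $j=2$. The spectral sequence of the double complex $C_{\ge2}(L)_n$ thus shows that the bracket induces an isomorphism
$$\big(C_2(\mathfrak a)/\partial C_3(\mathfrak a)\big)_n\cong\sigma H([L,L])_n.$$

Write $\mathfrak b=\operatorname{Lie}(V_{<n})$. Then $C(\mathfrak a)=C(\mathfrak b)\oplus\sigma x\cdot C(\mathfrak b)$ as complexes. Applying (F4) to $\mathfrak b$, we obtain
$$H([L,L])_n\cong\mathfrak b_n\oplus[x,V_{n-1}],\qquad\dim[x,V_{n-1}]=\dim V_{n-1}.\tag{12}$$
By Lemma 4, the second summand maps to zero in $H(L)$. It therefore lies in the image of $\delta$.

*Step 2: an upper bound for the rank of $\delta$.* The $d$-homology of $C_j(L)_{n-1}$ is $C_j(\mathfrak a)_{n-1}$ for every $j$. The subcomplex $f\otimes C_{\rm ev}(L)$ of (8) therefore gives an exact sequence
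$$0\to f\otimes\frac{C_{\rm ev}(\mathfrak a)_{n-1}}{\partial C_{\rm odd}(\mathfrak a)_{n-1}}\to H(Q)_n\to g\otimes\ker\big(\partial|_{C_{\rm odd}(\mathfrak a)_{n-1}}\big)\to0.\tag{13}$$
Let $S\subset H(Q)_n$ be the preimage of $g\otimes\partial C_{\rm ev}(\mathfrak a)_{n-1}$.

Apply Lemma 6 with $Y=\mathbb Qx\oplus V_{<n}$. Since $\operatorname{Lie}Y\to\mathfrak a$ is onto, every element of $S$ is represented by an element of $Z$. In particular $\delta(S)=0$.

The codimension of $S$ is the dimension of the Chevalley–Eilenberg homology of $\mathfrak a$ with $j$ odd and weight $n-1$. By (F4) and $n-1\ge2$, this equals $\dim V_{n-1}$.

*Step 3: the bounds agree.* Steps 1 and 2 give
$$\dim V_{n-1}\le\operatorname{rank}\delta\le\operatorname{codim}S=\dim V_{n-1}.$$
Hence $\ker\delta=S$ and $\operatorname{im}\delta=[x,V_{n-1}]$. By (11) and (12), the sequence
$$0\to\mathfrak b_n\to H(L)_n\to S\to0$$
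is exact. Choose $V_n\subset Z$ mapping isomorphically onto $S$. Then
$$H(L)_n=\mathfrak b_n\oplus V_n=\operatorname{Lie}(V_{\le n})_n,$$
which completes the induction. Since $C_0$ has weight zero, the description of $S$ by (13) is exactly (1) in weight $n$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** The subspace $V\subset Z$ defines a map of differential graded commutative algebras
$$\mathbb Q[x]\otimes\operatorname{Sym}(\operatorname{Lie}V)\to D,$$
where the source has zero differential. Filter both sides by powers of the positive-weight ideal. These filtrations are finite in each weight. By Proposition 5, the associated graded map is
$$\operatorname{Sym}(\mathbb Qx\oplus\operatorname{Lie}V)\to\operatorname{Sym}(L).$$
It is a quasi-isomorphism by Proposition 7, because symmetric powers commute with homology over $\mathbb Q$. Hence
$$E^3=H(D)\cong\mathbb Q[x]\otimes\operatorname{Pois}(V).$$
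The generators are permanent cycles, and the differentials are derivations of both product and bracket. Therefore $E^3=E^\infty$.

Lift a homogeneous basis of $V$ to $A$. Since $[x,A]=0$, this defines a Poisson map $\mathbb Q[x]\otimes\operatorname{Pois}(V)\to A$. It is an isomorphism on the associated graded of the Serre filtration, and hence an isomorphism. ∎

**Proof of Corollary B.** Let $v,\ell,s_j$ be the Poincaré series of $V$, $\operatorname{Lie}V$ and $C_j$. The first equation is the Poincaré–Birkhoff–Witt theorem, and the second is the definition of $C_j$.

Let $c_j$ be the series of $C_j/\ker\partial$, and $h_j$ that of the homology at $C_j$. Then
$$s_j=c_j+h_j+tc_{j+1}.$$
By (F4), $h_2=qt^2v$ and $h_j=0$ for $j\ge3$. Solving for $c_j$ and summing gives
$$\sum_{j=2,4,\dots}c_j=\sum_{m\ge2}a_ms_m-qt^2v.$$
On the other hand, (1) says
$$v=q^2t^3+qh_2+q(1+t^3)\sum_{j=2,4,\dots}c_j.$$
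Substitution gives the third equation, which expresses the weight-$n$ part of $v$ in terms of lower weights. The formula for the Betti numbers follows from Theorem A. ∎

**Proof of Corollary C.** Define the *excess* of a homogeneous element to be its degree minus its weight. We claim that all of $V$ has excess at least 1. This holds for $y$.

Suppose it holds in lower weights. The generator $\sigma x$ of $C$ has excess 0 and square zero, and all other generators have excess at least 2. So $C_j$ has excess at least 2 for $j\ge2$. The operations $f\otimes-$ and $g\otimes\partial(-)$ change excess by $-1$ and $+2$. The claim follows from (1).

By Theorem A, stabilisation is injective with cokernel $\operatorname{Pois}(V)_{n+1}$. This cokernel lies in degrees at least $n+2$, which gives the stable range.

For sharpness, $\sigma x\cdot\sigma V$ injects into $C_2/\partial C_3$ by (F4). Under (1), the elements
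$$z_1=y,\qquad z_{m+1}=f\otimes(\sigma x\cdot\sigma z_m)$$
are therefore nonzero in $V$. The element $z_m$ has weight $2m$ and degree $2m+1$. So surjectivity fails for $n=2m-1$ and $k=n+2$.

Finally, $\bigsqcup_n\mathcal L_n$ is equivalent to an algebra over the little 3-balls operad. As in [K, §2], the identity component of its group completion is $\Omega^3\mathcal Y$ for a 3-connected space $\mathcal Y$. By the group completion theorem, $H_*(\Omega^3\mathcal Y)$ is the weight-zero part of $A[x^{-1}]$. Since $x$ is Poisson-central, sending $b\in V_n$ to $x^{-n}b$ identifies this Poisson algebra with $\operatorname{Pois}(V)$.

By the Milnor–Moore theorem, the Hurewicz map identifies $\pi_{*+3}(\mathcal Y)\otimes\mathbb Q$ with the multiplicative indecomposables $\operatorname{Lie}V$. It takes Whitehead products to brackets, up to the standard sign [C]. Represent nonzero multiples of the basis elements $b$ by maps $S^{|b|+3}\to\mathcal Y$. The rational homotopy Lie algebra of a wedge of spheres is free, so $\bigvee_bS^{|b|+3}\to\mathcal Y$ is a rational equivalence. Looping three times completes the proof. ∎
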